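\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\bA{\mathbb{A}}
\newcommand\bF{\mathbb{F}}
\newcommand\cC{\mathcal{C}}
\newcommand\cG{\mathcal{G}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cK{\mathcal{K}}
\newcommand\cR{\mathcal{R}}
\newcommand\cU{\mathcal{U}}
\newcommand\cY{\mathcal{Y}}
\newcommand\fa{\mathfrak{a}}
\newcommand\g{\mathfrak{g}}
\newcommand\m{\mathfrak{m}}
\newcommand\eps{\varepsilon}
\newcommand\pd{\partial}
\newcommand\by{\times}
\newcommand\on{\mathbf{n}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
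\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ter}{Ter}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\begin{abstract}
We show that in characteristic zero, the moduli stack of integral curves of arithmetic genus $g$ has $2^{\Theta(g^2)}$ irreducible components. The components are obtained by converting rigid systems of matrices into generic curve singularities whose $\delta$-invariants are linear in the size of the matrices. As a consequence, the versal base of the monomial curve $k[[t^{g+1},\ldots,t^{2g+1}]]$ has at least $2^{cg^2}$ components for large $g$, with $c>0$ constant.
\end{abstract}

\title{Counting components of the moduli of integral curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

In \cite{Mum}, Mumford exhibited integral projective curves which are not limits of smooth curves, so the stack $\cC_g$ of integral curves of arithmetic genus $g$ is reducible once $g$ is large. His argument is a dimension count, and says neither what the extra components are nor how many there are. Finding them amounts to enumerating generic curve singularities, the one-dimensional counterpart of the problem studied for fat points in \cite{Iar}.

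Further non-smoothable curves were found in \cite{Pin} and \cite{Gre}, and \cite{Ste1}, \cite{Ste2} investigate which singularities occur generically on the resulting components. More recently, \cite{BGS} and \cite{Boz} have studied the stack of all reduced curves by means of schemes of subalgebras. The classical examples are specified by a few integers or by a numerical semigroup, and there are at most $4^g$ numerical semigroups of genus $g$. As far as we know, the rate of growth of the number $\nu(g)$ of irreducible components of $\cC_g$ has remained unknown.

We will determine the order of magnitude of $\log\nu(g)$. Theorem \ref{main} gives a constant $c>0$ for which
\[
2^{cg^2}\ \le\ \nu(g)\ \le\ (g+1)\,16^g\,3^{g^2}
\]
whenever $g$ is large. All of these components pass through a single monomial curve, so Corollary \ref{monomial} gives the same lower bound for the number of components in the versal base of $k[[t^{g+1},\ldots,t^{2g+1}]]$.

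The upper bound is just B\'ezout's theorem. For the lower bound, we encode equations in geometry as in \cite{Vak}, but the encoding has to be very economical, since about $g^2$ independent binary choices must fit inside a singularity with $O(g)$ branches. We therefore work with a fixed number of equations in large matrices, rather than with many equations in scalars. We must also stop the singularity from deforming to something simpler. Here we borrow an idea from the theory of Hilbert schemes of points, where components are detected by controlling tangents of negative weight (\cite{IE}), and where \cite{Jel} forces that control by adding an auxiliary frame to a given ideal. Our frames are of a different kind, being built from graphs.

Throughout, $k$ is an algebraically closed field of characteristic zero. We make no claims in positive characteristic, and no attempt to optimise $c$.

Section \ref{background} recalls how singular curves are obtained by pinching smooth ones. This leads to the upper bound (Proposition \ref{upper}), and to a first-order criterion for a family of singularities to fill out an open substack of $\cC_g$ (Lemma \ref{open}).

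In Section \ref{matrices}, we find one system of equations which has $2^{m^2}$ rigid solutions in $m\by m$ matrices for every $m$ (Proposition \ref{manysolns}). The point is that with suitable $3$-adic weights, matrix multiplication reduces modulo $3$ to entrywise multiplication. Proposition \ref{manyconfigs} then translates these solutions into rigid configurations of subspaces.

Section \ref{sings} associates a graded curve singularity to each configuration. Proposition \ref{negative} shows that it has no first-order deformations of negative weight. When the configuration is rigid, Proposition \ref{zero} and Corollary \ref{versal} account for all the remaining deformations. The resulting components are counted in Section \ref{components}.

\tableofcontents

\section{Background on singular curves}\label{background}

Write $k[\eps]$ for the dual numbers, and $V[\eps]:=V\otimes_kk[\eps]$.

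\begin{definition}
Let $\cC_g$ be the stack over $k$ of proper flat families of geometrically integral curves of arithmetic genus $g$, and let $\nu(g)$ be the number of its irreducible components.
\end{definition}

This is an open substack of the stack of all curves, so it is algebraic and locally of finite type (\cite{Sta}, \emph{Moduli of curves}).

\subsection{Pinching}

The constructions in this subsection are taken from \cite{Ish}, \cite{Fer} and \cite{BGS}.

\begin{definition}
Given a tuple $\on=(n_1,\ldots,n_N)$ of positive integers, set $A_{\on}:=\prod_i k[t]/(t^{n_i})$. Let $\Ter(\delta,\on)$ be the closed subscheme of a Grassmannian parametrising unital subalgebras of codimension $\delta$ in $A_{\on}$.

Let $\cJ_{h,\on}$ be the stack of smooth connected projective curves $\tilde X$ of genus $h$ equipped with a closed immersion $\Spec A_{\on}\to\tilde X$.
\end{definition}

Note that $\cJ_{h,\on}$ is smooth and irreducible, being open in a fibre product of jet spaces of the universal smooth curve of genus $h$.

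Given such a curve $\tilde X$ and a subalgebra $A'\subset A_{\on}$ of codimension $\delta$, the functions on $\tilde X$ whose restrictions lie in $A'$ define an integral curve $X$ of arithmetic genus $h+\delta$, with normalisation $\tilde X$. In families, the quotient $A_{\on}/A'$ is locally free, so $X$ is flat and its formation commutes with base change. We thus have a pinching morphism
\[
\cJ_{h,\on}\by\Ter(\delta,\on)\to\cC_{h+\delta}.
\]

\begin{proposition}\label{upper}
For all $g$, we have $\nu(g)\le (g+1)\,16^g\,3^{g^2}$.
\end{proposition}
\begin{proof}
If $X\in\cC_g(k)$ has geometric genus $h=g-\delta$, then its conductor defines a subscheme of $\tilde X$ of length $n\le2\delta$, by \cite{Ser} \S IV.11, and $X$ is obtained by pinching this subscheme. There are $g+1$ choices for $h$, and $4^g$ tuples $\on$ with sum at most $2g$. Since $\cJ_{h,\on}$ is irreducible, it suffices to show that each of the relevant schemes $\Ter(\delta,\on)$ has at most $4^g3^{g^2}$ irreducible components.

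The Grassmannian is covered by at most $2^n\le4^g$ standard affine charts, of dimension $\delta(n-\delta)\le g^2$. A point of a chart is the graph of a linear map $\phi$, and the condition that this graph be a unital subalgebra is given by equations of degree at most $3$ in $\phi$. By B\'ezout's theorem, the sum $\sum_Z 3^{\dim Z}\deg Z$ over the irreducible components $Z$ of an affine algebraic set cannot increase when we impose one such equation. Each chart therefore contributes at most $3^{g^2}$ components.
\end{proof}

\subsection{First-order deformations}\label{firstorder}

Let $E=k^N$, with pointwise multiplication, and take a graded subalgebra
\[
R=\bigoplus_{n\ge0}R_nt^n\subset E[t]
\]
with $R_0=k$ and $R_n=E$ for all $n\ge4$. Thus $\Spec R$ is a reduced curve with $N$ branches at the origin, and is smooth elsewhere. Write $\delta:=\dim E[t]/R$ and $\cK:=E[t,t^{-1}]$, and set $R_n:=0$ for $n<0$.

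The following description of the space $T^1(R)$ of first-order deformations is well known.

\begin{lemma}\label{T1}
There is an isomorphism
\[
T^1(R)\cong\operatorname{coker}\big(\Der_k(\cK,\cK)\to\Der_k(R,\cK/R)\big),
\]
under which a derivation $\pd$ corresponds to the subalgebra
\[
\{f+\eps f'\,:\,f\in R,\ f'\in\cK,\ f'\equiv\pd f \bmod R\}\subset\cK[\eps].
\]
\end{lemma}
\begin{proof}
Given a first-order deformation of $R$, inverting a lift of $t^4$ gives a deformation of the smooth algebra $\cK$, which must be trivial. Our deformation thus embeds in $\cK[\eps]$. By flatness, its image has the form above for a linear map $\pd:R\to\cK/R$, and such a subspace is a subalgebra precisely when $\pd$ is a derivation. An isomorphism between two of these deformations extends to an automorphism of $\cK[\eps]$ lifting the identity, and such automorphisms correspond to $\Der_k(\cK,\cK)$.
\end{proof}

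\begin{definition}
Say that $\pd\in\Der_k(R,\cK/R)$ has weight $j$ if it is given by maps $R_n\to E/R_{n+j}$. Say that it is \emph{inner} if it comes from $\Der_k(\cK,\cK)$.
\end{definition}

Since $R$ is finitely generated, every derivation is a finite sum of derivations of pure weight. The inner derivations of weight $j$ are those given on $R_n$ by $f\mapsto n\phi f$, for $\phi\in E$.

\begin{lemma}\label{open}
Set $\on=(4,\ldots,4)$, and take a smooth variety $\cY$ with a morphism $\cY\to\Ter(\delta,\on)$ sending a point $y_0$ to $R/t^4E[t]$. If the induced map $T_{y_0}\cY\to T^1(R)$ is surjective, then for every $h\ge0$ the image of
\[
\cJ_{h,\on}\by\cY\to\cC_{h+\delta}
\]
contains a non-empty smooth open substack.
\end{lemma}
\begin{proof}
Choose any point of $\cJ_{h,\on}$, and let $X$ be the curve obtained by pinching it at $y_0$. This is smooth away from one point $x$, where its completed local ring is the completion of $R$. First-order deformations of $X$ therefore map linearly to $T^1(R)$, and by hypothesis those coming from $\cY$ already map onto it.

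A deformation in the kernel is trivial on an affine neighbourhood $U$ of $x$, and also on the smooth affine curve $X-\{x\}$, so it is obtained by gluing along a vector field on $U-\{x\}$. The same vector field defines a deformation of $\tilde X$ which is trivialised near the preimage of $x$, and pinching this recovers our deformation of $X$. Thus the kernel comes from $\cJ_{h,\on}$.

After passing to a smooth atlas, we have a smooth scheme whose tangent space at some point surjects onto the first-order deformations of $X$. Minimal generators for the hull of $X$ then map to part of a regular system of parameters at this point. Hence the hull is a power series ring, and our morphism to $\cC_{h+\delta}$ is smooth at the point. The image of its smooth locus is the required open substack.
\end{proof}

\section{Configurations from matrices}\label{matrices}

\subsection{Rigid solutions}

\begin{definition}
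By a \emph{system}, we mean a finite list of non-commutative polynomial equations with integer coefficients. Say that a solution $(X_1,\ldots,X_n)$ in $\End(U)$ is \emph{rigid} if every solution in $\End(U)[\eps]$ lifting it is conjugate to it by an element $1+\eps\theta$, with $\theta\in\End(U)$.
\end{definition}

Fix $m\ge2$, and let $U=k^m$, with basis $v_0,\ldots,v_{m-1}$. Set $v_{-1}=v_m=0$, and index the rows and columns of matrices by $0,\ldots,m-1$.

\begin{definition}
Define matrices
\[
A:=(3^{-2ij})_{i,j},\quad C:=\diag(3^{i^2}),\quad C':=\diag(3^{(i+m)^2}),\quad D:=\diag(3^{-2mi}).
\]
\end{definition}

\begin{lemma}\label{coeffs}
There is a system, independent of $m$, which for each $m\ge2$ has a rigid solution in $\End(U)$ containing $A,C,C'$ and $D$, and commuting only with scalars.
\end{lemma}
\begin{proof}
We start with the equations
\[
[H,S]=2S,\quad [H,L]=-2L,\quad [S,L]=H,
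\]
and the solution $Sv_i=v_{i+1}$, $Hv_i=(2i-m+1)v_i$, $Lv_i=i(m-i)v_{i-1}$. This is the irreducible representation of $\mathfrak{sl}_2$ of dimension $m$, so it is rigid by Whitehead's lemma, and commutes only with scalars.

Rigidity is preserved if we adjoin new unknowns subject to inhomogeneous linear equations with a unique solution, since the solution remains unique over $k[\eps]$. In particular, we may adjoin products and inverses. The equations
\[
ST+\Pi=1,\quad \Pi S=0,\quad L\Pi=0,\quad [H,T]=-2T
\]
in $\Pi$ and $T$ have a unique solution, with $\Pi$ the coordinate projection onto $kv_0$ and $Tv_i=v_{i-1}$. Then $\Pi':=1-TS$ is the coordinate projection onto $kv_{m-1}$.

If a diagonal matrix $G=\diag(g_i)$ has already been adjoined, we have two further operations:
\begin{enumerate}
\item the equations $Z\Pi=\Pi$ and $ZS=SZG$ have the unique solution $Z=\diag(g_0g_1\cdots g_{i-1})$;
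\item the equations $[Z,S]=[Z,L]=0$ and $Z\Pi'=G\Pi'$ have as their unique solution the scalar matrix $Z=g_{m-1}$.
\end{enumerate}

Applying (1) to $9$ gives $Q:=\diag(3^{2i})$, and applying it to $3Q$ gives $C$. Applying (2) to $9Q$ and to $3QC$ gives the scalars $3^{2m}$ and $3^{m^2}$. Now applying (1) to $3^{2m}$ gives $D^{-1}$, and $C'=3^{m^2}D^{-1}C$. Finally, $A$ is the unique solution of
\[
(1-S)A\Pi=\Pi,\quad QAS=ATS,
\]
since these equations say that $Av_0=\sum_iv_i$ and that $QAv_{j+1}=Av_j$ for $j\le m-2$. None of the equations used depends on $m$.
\end{proof}

\begin{proposition}\label{manysolns}
There is a system $\cR$ which, for each $m\ge2$, has at least $2^{m^2}$ pairwise non-conjugate rigid solutions in $\End(k^m)$.
\end{proposition}
\begin{proof}
Write $X*Y:=XCY+DXC'YD$. We form $\cR$ by adjoining two unknowns $X,Y$ to the system of Lemma \ref{coeffs}, subject to
\begin{equation}\label{quad}
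X*A=A*Y,\qquad X*Y=A*A.
\end{equation}

Substituting $X_{il}=A_{il}x_{il}$ and $Y_{lj}=A_{lj}y_{lj}$ gives
\[
3^{(i+j)^2}(X*Y)_{ij}=\sum_{l=0}^{m-1}\Big(3^{(l-i-j)^2}+3^{(l+m-i-j)^2}\Big)x_{il}y_{lj}.
\]
As $0\le i+j\le2m-2$, exactly one of the exponents on the right vanishes, and it occurs for $l\equiv i+j\bmod m$. Thus (\ref{quad}) becomes a set of $2m^2$ equations over $\Z$ in $2m^2$ unknowns, whose reduction modulo $3$ is
\[
x_{i,i+j}=y_{i+j,j},\qquad x_{i,i+j}\,y_{i+j,j}=1,
\]
with indices read modulo $m$.

Each unknown appears here for exactly one pair $(i,j)$. There are therefore $2^{m^2}$ solutions over $\bF_3$, given by choosing a sign for each pair, and the Jacobian matrix is invertible at all of them. By Hensel's lemma, they lift to $\Z_3$. The locus of solutions with invertible Jacobian is thus a finite \'etale $\Q$-scheme of degree at least $2^{m^2}$, so it has at least that many $k$-points.

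Invertibility of the Jacobian means that these points have no non-trivial lifts to $k[\eps]$ while $A,C,C',D$ are held fixed, so they give rigid solutions of $\cR$. No two are conjugate, because only scalars commute with the solution of Lemma \ref{coeffs}.
\end{proof}

\subsection{Configurations of subspaces}

\begin{definition}\label{configdef}
A \emph{configuration} is a finite-dimensional vector space $M$ with a family $(K_s)_{0\le s\le r}$ of subspaces, not necessarily distinct, such that $r\ge2$, $K_0=K_1=0$ and $\sum_sK_s\ne M$. Isomorphisms of configurations are required to preserve the indexing.

A \emph{deformation} of the configuration is a family of linear maps $\theta_s:K_s\to M/K_s$ such that whenever $K_s\subset K_{s'}$, the maps $K_s\to M/K_{s'}$ induced by $\theta_s$ and $\theta_{s'}$ agree. Say that the configuration is \emph{rigid} if every deformation is induced by a single $\theta\in\End(M)$.
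\end{definition}

Equivalently, a deformation is a family of direct summands $\tilde K_s\subset M[\eps]$ which lift the $K_s$ and preserve all inclusions between them. In particular, equalities are preserved.

\begin{lemma}\label{lattice}
If $K_{s''}$ is the sum (resp.\ the intersection) of $K_s$ and $K_{s'}$, then in any deformation, $\tilde K_{s''}$ is the sum (resp.\ the intersection) of $\tilde K_s$ and $\tilde K_{s'}$.
\end{lemma}
\begin{proof}
In the first case, $\tilde K_s\oplus\tilde K_{s'}\to\tilde K_{s''}$ is surjective modulo $\eps$, hence surjective. In the second, the map
\[
M[\eps]/\tilde K_{s''}\to M[\eps]/\tilde K_s\oplus M[\eps]/\tilde K_{s'}
\]
of free $k[\eps]$-modules is injective modulo $\eps$, hence injective.
\end{proof}

\begin{proposition}\label{manyconfigs}
There is an integer $r$ such that for every $m\ge2$, there are at least $2^{m^2}$ pairwise non-isomorphic rigid configurations $(K_s)_{0\le s\le r}$ in a vector space of dimension $3m+1$.
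\end{proposition}
\begin{proof}
We use von Staudt's constructions, in the form given by von Neumann (\cite{vN} Part II). By introducing unknowns for partial sums and products, we may assume that $\cR$ has unknowns $X_1,\ldots,X_n$, and consists of the equation $X_1=1$ together with equations of the forms $X_c=X_aX_b$ and $X_c=X_a+X_b$.

Let $M:=U_1\oplus U_2\oplus U_3\oplus k$, where each $U_i$ is a copy of $U$, and write $u_i$ for the copy of $u\in U$ in $U_i$. For $i\ne j$ and $X\in\End(U)$, set $\Gamma_{ij}(X):=\{u_i-(Xu)_j:u\in U\}$. For $\{i,j,l\}=\{1,2,3\}$, we then have
\begin{align}
\Gamma_{il}(YX)&=\big(\Gamma_{ij}(X)+\Gamma_{jl}(Y)\big)\cap(U_i+U_l),\label{mult}\\
\Gamma_{12}(X+Y)&=\Big(\big((\Gamma_{12}(X)+U_3)\cap(\Gamma_{13}(Y)+U_2)\big)+\Gamma_{23}(1)\Big)\cap(U_1+U_2),\label{add}
\end{align}
and these identities also hold over $k[\eps]$.

Given a solution of $\cR$, consider all expressions formed from the subspaces $U_i$ and $\Gamma_{ij}(X_a)$ using at most six operations $+$ and $\cap$. These give a configuration, in which we take $K_0=U_1\cap U_2$ and $K_1=U_1\cap U_3$. The number of expressions depends only on $\cR$. An isomorphism between two such configurations preserves each $U_i$, and acts on all three in the same way because it preserves the $\Gamma_{ij}(1)$. It therefore conjugates one solution to the other.

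By Proposition \ref{manysolns}, it remains to show that a rigid solution gives a rigid configuration. Take a deformation. After applying an automorphism of $M[\eps]$ lifting the identity, we may assume that $\tilde U_i=U_i[\eps]$. By Lemma \ref{lattice}, the lift of $\Gamma_{ij}(X_a)$ lies in $U_i[\eps]\oplus U_j[\eps]$, so it equals $\Gamma_{ij}(X_a^{ij})$ for some lift $X_a^{ij}$ of $X_a$. Applying automorphisms of $U_2[\eps]$ and $U_3[\eps]$, we can arrange that $X_1^{12}=X_1^{13}=1$.

The equalities $\Gamma_{ij}(1)=\Gamma_{ji}(1)$ and (\ref{mult}) now give $X_1^{ij}=1$ for all $i,j$. Taking one factor in (\ref{mult}) to be $1$ then gives $X_a^{ij}=X_a^{il}=X_a^{jl}$, so $\tilde X_a:=X_a^{ij}$ is independent of $i$ and $j$. Lemma \ref{lattice}, (\ref{mult}) and (\ref{add}) show that the $\tilde X_a$ satisfy $\cR$, so they are conjugate to the $X_a$ by some $1+\eps\theta$. Letting this act on each $U_i[\eps]$ trivialises the deformation.
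\end{proof}

\section{Singularities from configurations}\label{sings}

For the whole of this section, fix a configuration $(K_s)_{0\le s\le r}$ in a vector space $M$ of dimension $d$, and set $\ell:=d+4$.

\subsection{Stars}

\begin{definition}
Let $\Lambda$ be the graph on $\Z/5\by\Z/\ell$ in which $(i,j)$ is joined to $(i\pm1,j)$ and $(i,j\pm1)$. We refer to the $5$-cycles with $j$ fixed as rows, and to the $\ell$-cycles with $i$ fixed as columns.

Let $E_\Lambda$ be the algebra of $k$-valued functions on the $10\ell$ edges of $\Lambda$. For a vertex $v$, define the \emph{star} $x_v\in E_\Lambda$ to be the indicator function of the four edges at $v$. Let $F_\Lambda\subset E_\Lambda$ be the span of the stars.
\end{definition}

For $u\ne v$, the product $x_ux_v$ is the indicator function of the edge $uv$ when $u$ and $v$ are adjacent (written $u\sim v$), and is $0$ otherwise. We also have
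\begin{equation}\label{starrel}
x_v^2=\sum_{u\sim v}x_ux_v,\qquad \sum_vx_v=2.
\end{equation}

\begin{lemma}\label{graph}
The graph $\Lambda$ has no triangles. Deleting a vertex together with its neighbours leaves a connected graph, while deleting at most two vertices leaves a connected graph containing an odd cycle.
\end{lemma}
\begin{proof}
The first statement holds because $\ell\ge5$. If we delete $(0,0)$ and its neighbours, then rows $2,\ldots,\ell-2$ are intact and form a connected subgraph. The surviving vertices of rows $\pm1$ are joined to rows $\pm2$, and those of row $0$ are joined to row $1$.

If we delete at most two vertices, then some row and some column are intact, and the union of all intact rows and columns is connected and contains a $5$-cycle. Take any surviving vertex. If its row has lost at most one vertex, then what remains of the row is connected and meets an intact column. Otherwise, its own column is intact.
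\end{proof}

\begin{lemma}\label{frame}
There is a subspace $W\subset E_\Lambda$ of dimension $d$, with $W\cap F_\Lambda=0$, having the following properties.
\begin{enumerate}
\item For any vertices $u,v$ (possibly equal), every element of $F_\Lambda\oplus W$ supported on the edges at $u$ and $v$ is a linear combination of $x_u$ and $x_v$.
\item If $f\in E_\Lambda$ has $x_vf\in F_\Lambda\oplus W$ for all $v$, then $f$ is constant.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $u,v$, the sum of $F_\Lambda$ with the space of functions supported on the edges at $u$ and $v$ has codimension at least $5\ell-8\ge d$. A general $W$ meets each of these finitely many subspaces in $0$. An element as in (1) must then lie in $F_\Lambda$, so is of the form $\sum_w\lambda_wx_w$. We have $\lambda_w+\lambda_{w'}=0$ for every edge $ww'$ avoiding $u$ and $v$, so Lemma \ref{graph} gives $\lambda_w=0$ for all $w\ne u,v$.

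For (2), the case $u=v$ of (1) shows that $f$ is constant on the support of each star, and $\Lambda$ is connected.
\end{proof}

\subsection{The graded ring}

\begin{definition}
A \emph{block} is a subset $b\subset\{0,\ldots,r\}$ with one or two elements; we abbreviate $\{s\}$ to $s$, and $\{s,s'\}$ to $ss'$. Set
\[
K_b:=\sum_{s\in b}K_s,\qquad M_b:=M/K_b.
\]

For each block, take a copy $E_b$ of $E_\Lambda$, with identity $1_b$, and let $F_b\subset E_b$ be the span of the stars. Choose an embedding of $M_b$ in $W\subset E_b$, and write $P_b:=F_b\oplus M_b$. Then set
\[
E:=\prod_bE_b,\quad P:=\bigoplus_bP_b,\quad F:=\bigoplus_bF_b,\quad B:=\bigoplus_bk1_b.
\]
\end{definition}

Thus $E=k^N$, for
\begin{equation}\label{Ndef}
N=10(d+4)\binom{r+2}{2}.
\end{equation}
By (\ref{starrel}), we have $B\subset F\subset P$, and both $F$ and $P$ are $B$-modules. Since $M_0=M$, we may regard $M$ as a subspace of $P$ via the diagonal map $M\to\bigoplus_bM_b$.

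For $w\in E$, write $w_b$ for its component in $E_b$, regarded as a scalar if $w\in B$. When $w_b\in P_b$, write $\bar w_b$ for its image in $P_b/F_b=M_b$. We will suppress the quotient maps $M\to M_s\to M_{ss'}$ from the notation.

\begin{definition}\label{Rdef}
Let $z_s:=\sum_{b\ni s}1_b$. Define $R=\bigoplus_nR_nt^n\subset E[t]$ by
\[
R_0:=k,\quad R_1:=\bigoplus_skz_s,\quad R_2:=F\oplus M,\quad R_3:=F+\sum_sz_sM,
\]
with $R_n:=E$ for $n\ge4$.
\end{definition}

Looking at the blocks with one element, we obtain the descriptions
\begin{align}
R_1&=\{c\in B\,:\,c_{ss'}=c_s+c_{s'}\text{ for all }s\ne s'\},\label{R1}\\
R_2&=\{w\in P\,:\,\bar w_b=\bar w_0\text{ in }M_b\text{ for all }b\},\label{R2}\\
R_3&=\{w\in P\,:\,\bar w_{ss'}=\bar w_s+\bar w_{s'}\text{ in }M_{ss'}\text{ for all }s\ne s'\}.\label{R3}
\end{align}
In particular, $R_n\subset B$ for $n\le1$, and $R_n\subset P$ for $n\le3$. Because $M_0=M_1=M$, we also have $R_2\cap E_b=F_b$ for all $b$.

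\begin{lemma}\label{ring}
The space $R$ is a subalgebra of $E[t]$, of codimension $\delta<4N$, generated by $R_1t$ and $R_2t^2$. Multiplication gives an isomorphism $\operatorname{Sym}^2R_1\to B$.
\end{lemma}
\begin{proof}
The last statement holds because $z_sz_{s'}=1_{ss'}$ for $s\ne s'$, while $z_s^2=z_s$. Thus $R_1R_1=B\subset R_2$. Since $\sum_sz_s$ vanishes nowhere, we have $R_1F=F$, so $R_1R_2=R_3$, and likewise $R_1E=E$. Finally, products of stars span $E$, so $R_2R_2=R_4$.
\end{proof}

\subsection{A family of deformations}

Fix a complement $R_2'$ to $B$ in $R_2$. By Lemma \ref{ring}, $R$ is generated by the elements $z_st$ together with $R_2't^2$.

\begin{definition}
Let $\cG\subset\prod_b\GL(E_b)$ be the subgroup fixing every $1_b$, with Lie algebra $\g$. Let $\fa$ be the vector space of tuples $a=(a_0,\ldots,a_r)$ for which $a_s$ lies in the span of
\[
\{1_b\,:\,|b|=2,\ K_s\subset K_b\}.
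\]
\end{definition}

Note that $\cG$ does not preserve the multiplication on $E$, but that it does commute with multiplication by $B$.

\begin{definition}\label{Ydef}
Let $\cY$ be the smooth variety of tuples $y=(a,\gamma,u,u')$, where
\begin{enumerate}
\item $a\in\fa$ is such that the products $(z_s+a_s)(z_{s'}+a_{s'})$, for $s\le s'$, form a basis of $B$;
\item $\gamma\in\cG$;
\item $u=(u_0,\ldots,u_r)$, with $u_s\in Et^2\oplus Et^3$;
\item $u':R_2'\to Et^3$ is a linear map.
\end{enumerate}
Define $R^y\subset E[t]$ to be the subalgebra generated by $t^4E[t]$ and the elements
\[
(z_s+a_s)t+u_s,\qquad \gamma(w)t^2+u'(w)\quad(w\in R_2').
\]
\end{definition}

Thus $R^{y_0}=R$ for $y_0:=(0,1,0,0)$.

\begin{lemma}\label{flat}
Let $V_a$ be the span of the elements $z_s+a_s$. For the filtration by order in $t$, the graded pieces of $R^y$ in degrees $0,1,2,3$ are
\[
k,\quad V_a,\quad \gamma R_2,\quad \gamma(V_aR_2).
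\]
The algebra $R^y$ has codimension $\delta$ in $E[t]$, and all of its branches are smooth.
\end{lemma}
\begin{proof}
Modulo $t^4$, the algebra is spanned by $1$, the generators, the pairwise products of the generators of order $1$, and the products of total order $3$. The leading terms of the first three kinds of element give bases for $k$, $V_a$ and $B\oplus\gamma R_2'=\gamma R_2$, while the last kind span $V_a\gamma(R_2)t^3=\gamma(V_aR_2)t^3$.

Since $V_aV_a=B$, there is no block on which $V_a$ vanishes, so the branches are smooth and $V_aF=F$. The definition of $\fa$ ensures that $(z_s+a_s)K_s=0$. Looking at the blocks with one element then gives $V_aR_2/F\cong\bigoplus_sM_s$, whose dimension is independent of $a$.
\end{proof}

We therefore have a morphism $\cY\to\Ter(\delta,(4,\ldots,4))$. Under Lemma \ref{T1}, a tangent vector $(a,\gamma,u,u')$ at $y_0$, now with $\gamma\in\g$, gives the derivation
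\begin{equation}\label{tangent}
z_st\mapsto a_st+u_s,\qquad wt^2\mapsto\gamma(w)t^2+u'(w)\quad(w\in R_2').
\end{equation}

\begin{definition}
Write $\pd_a$ and $\pd_\gamma$ for the derivations of weight $0$ given by the tangent vectors $(a,0,0,0)$ and $(0,\gamma,0,0)$.
\end{definition}

Both vanish on $B=R_1R_1\subset R_2$, by the Leibniz rule. Thus $\pd_a$ sends $z_s$ to $a_s$ and vanishes on $R_2$, while $\pd_\gamma$ vanishes on $R_1$ and is induced by $\gamma$ on $R_2$.

\subsection{Negative weights}

From now on, we represent the components $R_n\to E/R_{n+j}$ of a derivation by linear maps $R_n\to E$, all denoted by $\pd$.

\begin{proposition}\label{negative}
Every derivation $\pd:R\to\cK/R$ of negative weight is inner.
\end{proposition}
\begin{proof}
Let the weight be $-j$, with $j\ge1$. Then $R_{2-j}\subset B$ and $R_{4-j}\subset P$.

We begin with the stars, regarded as elements of $R_2$. Take a star $x_v$ in the block $b$. If $x$ is a star in any block, with support disjoint from that of $x_v$, then $xx_v=0$, so
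\[
x\,\pd x_v+x_v\,\pd x\in R_{4-j}\subset P.
\]
Lemma \ref{frame}(1) now shows that $\pd x_v$ is constant on the support of $x$. Thus $\pd x_v$ is constant on each block other than $b$. Within $b$, the absence of triangles means that every edge not containing $v$ has an endpoint which is not adjacent to $v$, so Lemma \ref{graph} shows that $\pd x_v$ is constant on the set of all these edges. Therefore
\[
\pd x_v\in f_v+B,
\]
for a function $f_v$ supported on the edges at $v$ in the block $b$.

Subtracting the inner derivation given by $\phi\in E$ replaces $f_v$ with $f_v-2\phi x_v$, so we may assume that $f_u(e)+f_v(e)=0$ for every edge $e=uv$ in every block. Applying $\pd$ to the first relation of (\ref{starrel}), and using $BF\subset P$, we then get
\[
2f_v=2x_vf_v-\sum_{u\sim v}(x_uf_v+x_vf_u)\in P.
\]
Hence $f_v=\lambda_vx_v$ for some $\lambda_v\in k$, with $\lambda_u+\lambda_v=0$ whenever $u\sim v$. Since $\Lambda$ is connected and contains an odd cycle, every $\lambda_v$ vanishes. We thus have $\pd F\subset B$. As $R_4$ is spanned by products of stars, it follows that
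\begin{equation}\label{R4}
w\,\pd w'+w'\,\pd w\in F+R_{4-j}\qquad\text{for all }w,w'\in R_2.
\end{equation}

We next show that $\pd$ vanishes on $R_2$. Taking $w'$ to be a star $x$ in (\ref{R4}) gives $x\,\pd w\in P$, so $\pd w\in B$ by Lemma \ref{frame}(2). Now take $w\in R_2$ with $\bar w_0\notin\sum_sK_s$, so that $\bar w_b\ne0$ for all $b$, and write $c:=\pd w$. Setting $w'=w$ in (\ref{R4}) gives $cw\in F+R_{4-j}$, and there are three cases.
\begin{enumerate}
\item If $j=1$, then (\ref{R3}) gives $c_{ss'}=c_s+c_{s'}$, so $c\in R_1$.
\item If $j=2$, then (\ref{R2}) gives $c_b=c_0$ for all $b$, so $c\in R_0$.
\item If $j\ge3$, then $cw\in F$, so $c=0$.
\end{enumerate}
In every case, $c\in R_{2-j}$. Such elements $w$ span $R_2$, because $\sum_sK_s\ne M$, so the map $R_2\to E/R_{2-j}$ is zero.

Finally, for $z\in R_1$ we have $z^2\in R_2$, so $z\,\pd z\in R_{2-j}\subset B$. The nowhere vanishing elements span $R_1$, so $\pd R_1\subset B$. Define linear forms on $R_1$ by $\zeta_b(z):=z_b$ and $\eta_b(z):=(\pd z)_b$, noting that $\zeta_0,\ldots,\zeta_r$ are linearly independent.

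If $j\ge2$, then the quadratic form $\zeta_b\eta_b$ is independent of $b$. Being divisible by $\zeta_0$, $\zeta_1$ and $\zeta_2$, it must vanish, so every $\eta_b$ is $0$. If $j=1$, then (\ref{R1}) gives
\[
(\zeta_s+\zeta_{s'})\eta_{ss'}=\zeta_s\eta_s+\zeta_{s'}\eta_{s'},
\]
so $\eta_s-\eta_{s'}$ is a scalar multiple of $\zeta_s+\zeta_{s'}$. For distinct $s,s',s''$, the forms $\zeta_s+\zeta_{s'}$, $\zeta_{s'}+\zeta_{s''}$ and $\zeta_{s''}+\zeta_s$ are linearly independent, while the three corresponding differences sum to $0$. Hence all the $\eta_s$ are equal, and the displayed equation shows that the $\eta_{ss'}$ share their common value. Thus $\pd R_1\subset R_0$.

In either case, the map $R_1\to E/R_{1-j}$ is zero, so $\pd=0$ by Lemma \ref{ring}.
\end{proof}

\subsection{Weight zero}

\begin{lemma}\label{oneblock}
Take a block $b$ and an element $w\in E$. If $zw\in R_3$ for all $z\in R_1$ vanishing on $b$, then $w\in R_2+E_b$.
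\end{lemma}
\begin{proof}
For each $b'\ne b$, some $z\in R_1$ vanishes on $b$ but not on $b'$, so $w_{b'}\in P_{b'}$. We need to find an element of $M$ mapping to $\bar w_{b'}$ for all $b'\ne b$. For $s\notin b$, applying (\ref{R3}) to $z_sw$ gives
\begin{equation}\label{section}
\bar w_{ss'}=\bar w_s\ \text{ in }M_{ss'},\qquad\text{for all }s'\ne s.
\end{equation}

If $b$ has one element, choose $o\in\{0,1\}$ not in $b$. For $s\notin b\cup\{o\}$, we have $M_{os}=M_s$, so (\ref{section}) gives $\bar w_s=\bar w_{os}=\bar w_o$ in $M_s$. Every block with two elements contains some $s\notin b$, so (\ref{section}) shows that $\bar w_o\in M$ is the required element.

If $b=pq$, we can also apply (\ref{R3}) to $(z_p-z_q)w$. This extends (\ref{section}) to every pair $s,s'$ with $ss'\ne b$, and gives $\bar w_p=\bar w_q$ in $M_{pq}$. Thus $\bar w_s=\bar w_{s'}$ in $M_{ss'}$ for all $s\ne s'$. Taking $s'=0$ shows that $\bar w_0\in M$ is the required element.
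\end{proof}

\begin{proposition}\label{zero}
If the configuration is rigid, then every derivation $\pd:R\to\cK/R$ of weight $0$ is the sum of an inner derivation and a derivation $\pd_a+\pd_\gamma$, for some $a\in\fa$ and $\gamma\in\g$.
\end{proposition}
\begin{proof}
We will reduce $\pd$ to $0$ by successively subtracting derivations of these three kinds. If $x\in F_b\subset R_2$, and $z\in R_1$ vanishes on $b$, then $zx=0$, so
\begin{equation}\label{zx}
z\,\pd x+x\,\pd z\in R_3.
\end{equation}

Taking components in $E_b$ gives $x\,\pd z\in P_b$, so $\pd z$ is constant on $b$ by Lemma \ref{frame}(2). The map $R_1\to E_b/k1_b$ induced by $\pd$ thus factors through evaluation on $b$. As this holds for every block, there exists $\phi\in E$ with $\pd z-\phi z\in B$ for all $z\in R_1$. Subtracting an inner derivation, we may assume that $\pd R_1\subset B$. Changing representatives by elements of $R_1$, we may also assume that each $\pd z_s$ vanishes on all blocks with one element.

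The Leibniz rule now shows that $\pd:R_2\to E/R_2$ vanishes on $B=R_1R_1$. Moreover, the second term of (\ref{zx}) lies in $F\subset R_3$, so Lemma \ref{oneblock} gives $\pd F_b\subset R_2+E_b$. The restriction of $\pd$ to $F$ is therefore induced by some $\gamma\in\g$. Subtracting $\pd_\gamma$, we may assume that it is zero.

Next, take $w\in K_s\subset M\subset R_2$. Then $z_sw=0$, so
\begin{equation}\label{zw}
z_s\,\pd w+w\,\pd z_s\in R_3.
\end{equation}
This element vanishes on all one-element blocks other than $s$. For a two-element block $b$ not containing $s$, (\ref{R3}) thus gives $(\pd z_s)_b\,\bar w_b=0$. Hence $(\pd z_s)_b=0$ unless $K_s\subset K_b$, which means that $a:=(\pd z_s)_s$ lies in $\fa$. Subtracting $\pd_a$, we may assume that $\pd R_1=0$.

Now (\ref{zw}) and (\ref{R3}) say that for $w\in K_s$ and $b\ni s$, we have $(\pd w)_b\in P_b$, with
\begin{equation}\label{compat}
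\overline{(\pd w)}_b=\overline{(\pd w)}_s\quad\text{in }M_b.
\end{equation}
Define $\theta_s:K_s\to M/K_s$ by $\theta_s(w):=\overline{(\pd w)}_s$. If $K_s\subset K_{s'}$, then applying (\ref{compat}) with $b=ss'$, for both $s$ and $s'$, shows that $\theta_s$ and $\theta_{s'}$ induce the same map $K_s\to M/K_{s'}$. Thus $(\theta_s)_s$ is a deformation in the sense of Definition \ref{configdef}, and by rigidity it is induced by some $\theta\in\End(M)$.

Since $M\subset R_2$, we may replace our representative $\pd:M\to E$ with $\pd-\theta$, so that every $\theta_s$ vanishes. By (\ref{compat}), the map $M\to E_b/F_b$ induced by $\pd$ then kills $K_s$ for all $s\in b$, so it factors through $M_b$. As $M_b\cap F_b=0$, it is induced by an endomorphism $\gamma_b$ of $E_b$ vanishing on $F_b$. These endomorphisms form an element $\gamma\in\g$, and $\pd-\pd_\gamma$ vanishes on $R_1$ and $R_2$, so is $0$ by Lemma \ref{ring}.
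\end{proof}

\begin{corollary}\label{versal}
If the configuration is rigid, then the map $T_{y_0}\cY\to T^1(R)$ is surjective.
\end{corollary}
\begin{proof}
By Lemma \ref{T1} and Propositions \ref{negative} and \ref{zero}, we need only consider derivations of positive weight. Since $\cK/R$ vanishes in degrees $\ge4$, the values of such a derivation on the generators are of the form (\ref{tangent}), with $a=0$ and $\gamma=0$.
\end{proof}

\section{Components from singularities}\label{components}

\subsection{Moduli of integral curves}

\begin{theorem}\label{main}
There is a constant $c>0$ such that for all sufficiently large $g$,
\[
2^{cg^2}\le\nu(g)\le(g+1)\,16^g\,3^{g^2}.
\]
The lower bound still holds if we count only generically smooth components whose general member has a single singular point, all of whose branches are smooth.
\end{theorem}
\begin{proof}
The upper bound is Proposition \ref{upper}. For the lower bound, take $r$ as in Proposition \ref{manyconfigs}, and set
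\[
\beta:=80\binom{r+2}{2},\qquad m:=\lfloor g/(4\beta)\rfloor.
\]
Assume that $m\ge2$, and choose a set $\Xi$ of $2^{m^2}$ pairwise non-isomorphic rigid configurations with $d=3m+1$. By (\ref{Ndef}), the associated singularities all have the same number $N\le\beta m$ of branches, and have $\delta<4N\le g$.

For each $\xi\in\Xi$, Corollary \ref{versal} allows us to apply Lemma \ref{open} with $h=g-\delta$. This gives a non-empty smooth open substack $\cU_\xi\subset\cC_g$, each of whose $k$-points is obtained by pinching a smooth curve along one of the algebras $R^y$ associated to $\xi$. By Lemma \ref{flat}, such a curve has a single singular point, with $N$ smooth branches.

We claim that a curve $X$ lies in $\cU_\xi$ for at most $N!$ values of $\xi$. Let $p_1,\ldots,p_N\in\tilde X$ be the points over the singularity. The local functions on $X$ vanishing to order at least $2$ at every $p_i$ span a subspace
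\[
V\subset E':=\bigoplus_i\m_{p_i}^2/\m_{p_i}^3.
\]
An ordering of the points $p_i$ divides them into blocks, giving a decomposition $E'=\bigoplus_bE'_b$. It thus determines a vector space $M':=V/\bigoplus_b(V\cap E'_b)$, with subspaces
\[
K'_s:=\ker\big(M'\to E'_s/(V\cap E'_s)\big).
\]
If $X\in\cU_\xi$, then for the ordering given by the pinching construction, Lemma \ref{flat} identifies $V$ with $\gamma R_2$, for some $\gamma$ preserving the blocks. Since $R_2\cap E_b=F_b$, the family $(K'_s)_s$ in $M'$ is then isomorphic to $\xi$. There are $N!$ orderings, which proves the claim.

Each $\cU_\xi$ contains the generic point of some irreducible component of $\cC_g$. Finitely many open substacks containing the same generic point have a $k$-point in common, so no component arises from more than $N!$ elements of $\Xi$. The number of components obtained is therefore at least
\[
2^{m^2}/N!\ \ge\ 2^{m^2-\beta m\log_2(\beta m)},
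\]
and any positive $c<(4\beta)^{-2}$ will do.
\end{proof}

\begin{remark}
The components in this proof all arise by pinching along subalgebras of the single algebra $(k[t]/(t^4))^N$. The growth of $\nu(g)$ thus does not come from any variety in the number of branches or in their individual singularities. We do not know whether $g^{-2}\log\nu(g)$ converges.
\end{remark}

\subsection{A monomial curve}

\begin{corollary}\label{monomial}
For all sufficiently large $g$, the base of the miniversal deformation of the curve singularity $k[[t^{g+1},t^{g+2},\ldots,t^{2g+1}]]$ has at least $2^{cg^2}$ irreducible components.
\end{corollary}
\begin{proof}
Let $X_g\in\cC_g(k)$ be the curve obtained by adding a smooth point at infinity to $\Spec k[t^{g+1},\ldots,t^{2g+1}]$. We first use the construction of \cite{Pin} \S13 to see that every $X\in\cC_g(k)$ degenerates to $X_g$.

In characteristic zero, the $g$-dimensional space $\mathrm{H}^0(X,\omega_X)$ has vanishing orders $0,1,\ldots,g-1$ at a general smooth point $p$. By Riemann--Roch, the functions on $X-\{p\}$ then have pole orders $0,g+1,g+2,\ldots$ at $p$. Let $S:=\bigoplus_{n\ge0}\mathrm{H}^0(X,\mathcal{O}_X(np))$, with $\sigma\in S_1$ the section $1$. Then $X=\Proj S$, and taking leading coefficients at $p$ gives
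\[
S/\sigma S\cong k[t^{g+1},\ldots,t^{2g+1}].
\]
The Rees construction for the $\sigma$-adic filtration now gives a flat family over $\bA^1$, with fibre $X$ away from $0$, and fibre $\Proj\big((S/\sigma S)[\sigma]\big)=X_g$ at $0$.

Thus $X_g$ lies on every irreducible component of $\cC_g$, so its hull has at least $\nu(g)$ irreducible components. For a reduced curve, the map from global deformations to deformations of the singularities is formally smooth. The hull of $X_g$ is therefore a power series ring over the hull of its singularity, and the result follows from Theorem \ref{main}.
\end{proof}

\end{document}
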